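\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\wa}{\mathbf{a}}
\newcommand{\perf}{\mathrm{perf}}

\title[Unirationality of Deligne--Lusztig varieties]{Unirationality of Deligne--Lusztig varieties and of supersingular loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
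We prove that all Deligne--Lusztig varieties of types $A_n$, $B_n$, $C_n$, $D_n$, $E_6$, $E_7$, ${}^2A_{2n-1}$ and ${}^2D_n$ have components that are rational up to a purely inseparable extension. We use this to show that, for $g\geq 2$, the components of the supersingular locus in a fine moduli space of principally polarized abelian varieties of dimension $g$ are unirational if and only if $g$ is even.
\end{abstract}

\maketitle

Let $k$ be an algebraic closure of $\FF_p$ and let $q$ be a power of $p$. Shioda \cite{Shioda1} discovered that the Fermat surface of degree $q+1$ over $k$ is unirational, although it is of general type for $q\geq 4$. He conjectured that every simply connected supersingular surface is unirational \cite{Shioda2}. A counterexample has been given by Church \cite{Church}, so supersingularity alone does not decide which varieties are unirational. Shioda's surface is birational to one of the Deligne--Lusztig varieties $X(w)$, which are attached to a reductive group $G$ over $\FF_q$ and an element $w$ of its Weyl group. In this article we ask which of these varieties are unirational, and we ask the same about the moduli spaces of supersingular abelian varieties.

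In section \ref{sec:lang} we replace $X(w)$ by an \'etale cover of affine space whose Galois group is a Sylow $p$-subgroup of $G(\FF_q)$. In section \ref{sec:devissage} we compare this cover with the one attached to a quotient by a normal subgroup $N$. If $N$ is the unipotent radical of a parabolic subgroup and is commutative, then the first cover is a smooth unipotent group scheme over the second. This leads to our main result (Theorem \ref{main}): if $G$ is of type
$$A_n,\quad B_n,\quad C_n,\quad D_n,\quad E_6,\quad E_7,\quad {}^2A_{2n-1}\quad\text{or}\quad {}^2D_n,$$
then for all $q$ and all $w$, each component of $X(w)$ is the target of a purely inseparable dominant rational map from a projective space. The statement is false for the remaining classical type ${}^2A_{2n}$ (Proposition \ref{oddunitary}).

Now let $\SSS_{g,n}$ be the supersingular locus in the moduli space of principally polarized abelian varieties of dimension $g\geq2$ over $k$ with level $n$ structure, where $n\geq 3$ is prime to $p$. Its components have dimension $\lfloor g^2/4\rfloor$ \cite{LO}. They are rational curves for $g=2$, and they are ruled over a Fermat curve of positive genus for $g=3$ (cf.\ \cite{MB}, \cite{KO}). In section \ref{sec:ss} we treat all $g$: a component of $\SSS_{g,n}$ is unirational if and only if $g$ is even (Theorem \ref{parity}).

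For Deligne--Lusztig varieties our answer is not complete. The method does not reach the types $G_2$, $F_4$, $E_8$, ${}^3D_4$ and ${}^2E_6$, and in type ${}^2A_{2n}$ it decides the question only for some $w$ (cf.\ Question \ref{open}).

\section{Introduction}

Varieties are reduced and defined over $k$, but need not be irreducible. By a component we mean an irreducible component. The perfect closure of a field $K$ is denoted by $K^{\perf}$.

\begin{dfn}
For irreducible varieties $X$ and $Y$, we write $X\approx Y$ if the fields $k(X)^{\perf}$ and $k(Y)^{\perf}$ are isomorphic over $k$. We call $X$ \emph{inseparably rational} if $X\approx \A^d$ for some $d$. We call $X$ \emph{unirational} if there is a dominant rational map from a projective space to $X$.
\end{dfn}

The field $k(X)$ is finitely generated. Hence $X$ is unirational if and only if $k(X)^{\perf}$ embeds over $k$ into $k(t_1,\ldots,t_d)^{\perf}$ for some $d$. Likewise, $X$ is inseparably rational if and only if there is a purely inseparable dominant rational map $\PP^d\dashrightarrow X$. Both notions depend only on $k(X)^{\perf}$, so we use them also for perfections of varieties.

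\begin{lemma}\label{basic}
\begin{enumerate}
\item[\textup{(i)}] If a dominant morphism $Y\to X$ of irreducible varieties is injective on $k$-points, then $Y\approx X$.
\item[\textup{(ii)}] A normal proper inseparably rational variety $X$ is simply connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The morphism is generically finite, and its separable degree is the number of points in a general fiber.

(ii) A purely inseparable dominant rational map $\PP^d\dashrightarrow X$ is defined on an open set $V$ whose complement has codimension at least two. By purity of the branch locus, $V$ is simply connected. Let $X'\to X$ be a connected finite \'etale cover. Then $X'$ is irreducible and $k(X')\otimes_{k(X)}k(V)$ is a field. Thus $X'\times_XV$ is a connected \'etale cover of $V$, and so its degree is one.
\end{proof}

Let $G$ be a connected reductive group over $k$, defined over $\FF_q$, with Frobenius endomorphism $F$. Fix an $F$-stable Borel subgroup $B$ and an $F$-stable maximal torus in $B$, with Weyl group $W$. Let $U$ be the unipotent radical of the Borel subgroup \emph{opposite} to $B$. We call the roots of $U$ positive, and we write $S$ for the set of simple roots. For a positive root $\alpha$ we fix a parametrization $x_\alpha\colon\Ga\to U$ of its root subgroup, and we write $s_\alpha$ for its reflection. The map $F$ acts on $S$ by an automorphism of the Dynkin diagram.

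\begin{dfn}
The \emph{Deligne--Lusztig variety} of $w\in W$ is
$$X(w)=\{hB\in G/B \mid h^{-1}F(h)\in BwB\}.$$
\end{dfn}

This variety is smooth of pure dimension $\ell(w)$ \cite[\S 1]{DL}. By Lang's theorem its preimage in $G$ is a $G^F$-torsor over the irreducible variety $BwB$. Therefore $G^F$ permutes the components of $X(w)$ transitively, and they are all isomorphic.

\begin{dfn}\label{admissible}
Let $I\subseteq S$ be $F$-stable. For a connected component $D$ of the Dynkin diagram of $I$, let $F_D$ be the automorphism of $D$ induced by the smallest power of $F$ that preserves $D$. We call $I$ \emph{admissible} if every pair $(D,F_D)$ is of type $A_n$, $B_n$, $C_n$, $D_n$, $E_6$, $E_7$, ${}^2A_{2n-1}$ or ${}^2D_n$. We call $G$ admissible if $S$ is.
\end{dfn}

We close the section with an account of earlier work. Some of the varieties $X(w)$ are visibly rational. For the longest element, $X(w)$ is open in $G/B$, and for a standard Coxeter element of $\mathrm{GL}_n$ it is open in $\PP^{n-1}$ \cite[\S 2]{DL}. Shioda's example corresponds to a Coxeter element in type ${}^2A_3$. His theorem was extended to Fermat hypersurfaces of higher dimension by Shioda and Katsura \cite{SK}, and to certain complete intersections of similar hypersurfaces by Shimada \cite{Shimada}. The period domains of supersingular K3 surfaces \cite{Ogus} are closures of Deligne--Lusztig varieties of type ${}^2D_n$. Bragg and Lieblich \cite{BL}, following Rudakov--Shafarevich and Liedtke, relate consecutive period domains by fibrations in additive groups. These fibrations are the closest precedent known to us for Proposition \ref{key}. The coordinates that we use are due to Lusztig \cite[\S 2]{Lusztig} for Coxeter elements, and were used for general $w$ by Dudas \cite{Dudas}. Both authors apply them to quotients of $X(w)$ by finite unipotent groups, whereas we are concerned with $X(w)$ itself.

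\section{Lang torsors}\label{sec:lang}

In this section we pass from the flag variety to the group $U$. For the later induction we have to allow words that are not reduced.

For an $F$-stable subset $I\subseteq S$, let $U_I\subseteq U$ be generated by the root subgroups of the positive roots in the span of $I$. It is a connected $F$-stable unipotent group.

\begin{dfn}
For a finite sequence $\wa=(\alpha_1,\ldots,\alpha_l)$ of elements of $I$, put
$$\pi_{\wa}\colon \A^l\to U_I,\qquad \pi_{\wa}(t)=x_{\alpha_1}(t_1)\cdots x_{\alpha_l}(t_l),$$
and define
$$Y_I(\wa)=\{(u,t)\in U_I\times\A^l \mid u^{-1}F(u)=\pi_{\wa}(t)\}.$$
\end{dfn}

The projection $Y_I(\wa)\to\A^l$ is a pullback of the Lang map of $U_I$, so it is an \'etale torsor under $U_I^F$. It follows that $Y_I(\wa)$ is smooth of pure dimension $l$, that its components are all isomorphic, and that each of them maps onto $\A^l$.

\begin{prop}\label{compare}
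Let $w=s_{\alpha_1}\cdots s_{\alpha_l}$ be a reduced expression, and put $\wa=(\alpha_1,\ldots,\alpha_l)$. If $X$ is a component of $X(w)$ and $Y$ is a component of $Y_S(\wa)$, then $X\approx Y$.
\end{prop}

\begin{proof}
Let $\alpha\in S$ and $c\in k^*$. The element $x_\alpha(c)$ lies in the parabolic subgroup $B\cup Bs_\alpha B$ but not in $B$, so it lies in $Bs_\alpha B$. As the expression for $w$ is reduced, $\pi_{\wa}$ maps $\Gm^l$ into $BwB$.

For $t\in\Gm^l$, the points $x_{\alpha_1}(t_1)\cdots x_{\alpha_j}(t_j)B$, $0\leq j\leq l$, form a gallery of type $\wa$ from $B$ to $\pi_{\wa}(t)B$. A gallery of a given reduced type is determined by its endpoints, and the map $U\to G/B$ is injective. Hence $\pi_{\wa}(t)$ determines all the partial products, and so $\pi_{\wa}$ is injective on $\Gm^l$.

Let $Y^\circ\subseteq Y$ be the preimage of $\Gm^l$, which is a dense open subset. By the above, $(u,t)\mapsto uB$ is an injective morphism $Y^\circ\to X(w)$. Both sides have dimension $l$, so $Y^\circ$ dominates a component of $X(w)$. That component is isomorphic to $X$, and Lemma \ref{basic}(i) applies.
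\end{proof}

\section{D\'evissage}\label{sec:devissage}

\subsection{Generalities}

Let $J\subseteq I$ be $F$-stable subsets of $S$. Let $N\subseteq U_I$ be generated by the root subgroups of the positive roots that lie in the span of $I$ but not in the span of $J$. Then $N$ is a connected $F$-stable normal subgroup, and $U_I=N\rtimes U_J$.

Given a sequence $\wa=(\alpha_1,\ldots,\alpha_l)$ in $I$, put
$$E=\{j\mid \alpha_j\notin J\},\qquad e=\#E.$$
We write $\wa'$ and $t'$ for the sequences obtained from $\wa$ and $t$ by deleting the entries indexed by $E$. The projection $U_I\to U_J$, $u\mapsto u'$, commutes with $F$ and sends $\pi_{\wa}(t)$ to $\pi_{\wa'}(t')$. It therefore induces a morphism
$$\rho\colon Y_I(\wa)\to Y_J(\wa'),\qquad (u,t)\mapsto(u',t').$$

\begin{lemma}\label{dominant}
Every component of $Y_I(\wa)$ dominates a component of $Y_J(\wa')$.
\end{lemma}

\begin{proof}
Its image maps onto $\A^{l-e}$, and $Y_J(\wa')$ has pure dimension $l-e$.
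\end{proof}

\begin{prop}\label{key}
Assume that $N$ is commutative.
\begin{enumerate}
\item[\textup{(i)}] The morphism $\rho$ makes $Y_I(\wa)$ into a smooth commutative group scheme over $Y_J(\wa')$, with unipotent fibers of dimension $e$.
\item[\textup{(ii)}] If $Y$ is a component of $Y_I(\wa)$ and $Y'$ is a component of $Y_J(\wa')$, then $Y\approx Y'\times\A^e$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) For $j\in E$, let $c_j\in U_J$ be the product, in increasing order, of the elements $x_{\alpha_i}(t_i)$ with $i<j$ and $i\notin E$. It depends only on $t'$. Moving the factors that lie in $U_J$ to the right gives
$$\pi_{\wa}(t)=\Big(\prod_{j\in E}c_j\,x_{\alpha_j}(t_j)\,c_j^{-1}\Big)\cdot\pi_{\wa'}(t').$$
Writing $u=\nu u'$ with $\nu\in N$ and $u'\in U_J$, we also have
$$u^{-1}F(u)=\big(u'^{-1}\,\nu^{-1}F(\nu)\,u'\big)\cdot\big(u'^{-1}F(u')\big).$$
In both formulas the first factor lies in $N$ and the second in $U_J$. So $(u,t)$ belongs to $Y_I(\wa)$ if and only if $(u',t')$ belongs to $Y_J(\wa')$ and
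\begin{equation}\label{linear}
\nu^{-1}F(\nu)=\prod_{j\in E}(u'c_j)\,x_{\alpha_j}(t_j)\,(u'c_j)^{-1}.
\end{equation}
This equivalence holds for points with values in any $k$-algebra.

Fix $(u',t')$. Since $N$ is commutative, the left side of \eqref{linear} is a homomorphism in $\nu\in N$, and the right side is a homomorphism in $(t_j)_{j\in E}\in\Ga^e$. Thus $Y_I(\wa)$ is a closed subgroup scheme of the constant group scheme $N\times\Ga^e$ over $Y_J(\wa')$. By \eqref{linear}, its projection to $\Ga^e\times Y_J(\wa')$ is a pullback of the Lang map of $N$, hence is finite \'etale. This proves (i).

(ii) Put $K=k(Y')$, and let $H$ be the identity component of the fiber of $\rho$ over the generic point of $Y'$. It is a smooth connected unipotent $K$-group of dimension $e$, and in particular it is geometrically integral. Its closure in $Y_I(\wa)$ is irreducible of dimension $l$, so it is a component. All components are isomorphic, and hence $k(Y)\cong K(H)$.

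Over a perfect field, a smooth connected unipotent group is isomorphic as a variety to an affine space \cite[\S\S 14.2--14.3]{Springer}. Therefore
$$K(H)\otimes_KK^{\perf}\cong K^{\perf}(z_1,\ldots,z_e).$$
The left side is a purely inseparable extension of $K(H)$. Taking perfect closures, we get $k(Y)^{\perf}\cong K(z_1,\ldots,z_e)^{\perf}$.
\end{proof}

\subsection{Main result}

We first check that for admissible groups the proposition can be applied repeatedly.

\begin{lemma}\label{chain}
Every nonempty admissible set $I$ has a proper admissible subset $J$ for which the group $N$ is commutative.
\end{lemma}

\begin{proof}
Let $D$ be a connected component of $I$. We choose a root $\alpha\in D$ as in the following table, where roots are numbered as in \cite{Bourbaki}.
$$\begin{array}{c|cccccccc}
(D,F_D)&A_n&B_n&C_n&D_n&E_6&E_7&{}^2A_{2n-1}&{}^2D_n\\ \hline
\alpha&\alpha_1&\alpha_1&\alpha_n&\alpha_1&\alpha_1&\alpha_7&\alpha_n&\alpha_1\\
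D\setminus\{\alpha\}&A_{n-1}&B_{n-1}&A_{n-1}&D_{n-1}&D_5&E_6&A_{n-1}\sqcup A_{n-1}&{}^2D_{n-1}
\end{array}$$
We use the usual identifications in small rank, such as ${}^2D_3={}^2A_3$. In each case $\alpha$ is fixed by $F_D$ and has coefficient one in the highest root of $D$.

Let $O$ be the $F$-orbit of $\alpha$, and put $J=I\setminus O$. The last row shows that $J$ is admissible; in type ${}^2A_{2n-1}$ the two copies of $A_{n-1}$ are exchanged by $F_D$, and $F_D^2$ is trivial on each. The set $O$ meets each connected component of $I$ in at most one root. Hence for any positive root in the span of $I$, the sum of its coefficients on $O$ is $0$ or $1$. The roots of $N$ are those with sum $1$. If $\beta$ and $\gamma$ are two of them, no $i\beta+j\gamma$ with $i,j\geq1$ is a root. By Chevalley's commutator formula, $N$ is commutative.
\end{proof}

\begin{thm}\label{main}
Let $G$ be admissible. Then for every $w\in W$, every component of $X(w)$ is inseparably rational, and in particular unirational.
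\end{thm}

\begin{proof}
We show by induction on $\#I$ that the components of $Y_I(\wa)$ are inseparably rational for every admissible $I$ and every sequence $\wa$ in $I$. For $I=\emptyset$ the variety is a point. Otherwise choose $J$ as in Lemma \ref{chain}. By Proposition \ref{key}, a component $Y$ of $Y_I(\wa)$ satisfies $Y\approx Y'\times\A^e$, where $Y'$ is a component of $Y_J(\wa')$. By induction $Y'\approx\A^{l-e}$, and so $Y\approx\A^l$. The theorem follows from the case $I=S$ and Proposition \ref{compare}.
\end{proof}

\begin{cor}
Let $G$ be admissible and let $w\in W$.
\begin{enumerate}
\item[\textup{(i)}] Every normal proper variety birational to a component of $X(w)$ is simply connected.
\item[\textup{(ii)}] For a parabolic subgroup $P\supseteq B$, every component of the variety
$$X_P(w)=\{hP\in G/P\mid h^{-1}F(h)\in PwF(P)\}$$
is unirational.
\end{enumerate}
\end{cor}

\begin{proof}
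Part (i) follows from Lemma \ref{basic}(ii). The preimage of $X_P(w)$ in $G/B$ is the finite union of the $X(v)$ with $BvB\subseteq PwF(P)$. So every component of $X_P(w)$ is dominated by a component of some $X(v)$, which gives (ii).
\end{proof}

Among the classical types, the admissible ones are exactly those for which the theorem holds.

\begin{prop}\label{oddunitary}
Let $G$ be of type ${}^2A_{2n}$, and let $J$ consist of the two middle simple roots. Suppose that some reduced expression of $w$ has exactly one letter from $J$, as is the case for a twisted Coxeter element. Then no component of $X(w)$ is unirational.
\end{prop}

\begin{proof}
Let $\wa$ be this expression, so that $\wa'=(\alpha)$ for some $\alpha\in J$. If a component of $X(w)$ were unirational, then by Proposition \ref{compare} and Lemma \ref{dominant} so would be a component $Y'$ of $Y_J(\wa')$. Apply Proposition \ref{compare} to the Levi subgroup attached to $J$. It shows that $Y'\approx X'$, where $X'$ is a Deligne--Lusztig curve of type ${}^2A_2$. Up to a bijective morphism, $X'$ is an open subset of the curve of isotropic lines in a Hermitian space of dimension three. This is the Fermat curve of degree $q+1$. Its genus $q(q-1)/2$ is positive, so it is not unirational.
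\end{proof}

In types $G_2$, $F_4$, $E_8$, ${}^3D_4$ and ${}^2E_6$, no $F$-fixed simple root has coefficient one in the highest root, so the proof of Lemma \ref{chain} does not extend.

\begin{question}\label{open}
Are the varieties $X(w)$ unirational for Coxeter elements $w$ in these five types? In particular, are the surfaces of types $G_2$ and ${}^3D_4$ unirational for all $q$?
\end{question}

\section{Supersingular loci}\label{sec:ss}

\subsection{Affine Deligne--Lusztig varieties}

Let $\OO$ be the ring of Witt vectors of $k$, let $L=\OO[1/p]$, and let $\sigma$ be the Frobenius automorphism of $L$. Let $\mathbf{H}$ be a reductive group over $\mathbf{Z}_p$. Choose a $\sigma$-stable Iwahori subgroup $\mathcal{I}$ of $\mathcal{K}=\mathbf{H}(\OO)$. Write $\widetilde W$ for the Iwahori--Weyl group and $\widetilde S$ for its set of simple reflections. For $b\in\mathbf{H}(L)$, $w\in\widetilde W$ and a cocharacter $\mu$, put
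\begin{align*}
X_w(b)&=\{h\mathcal{I}\mid h^{-1}b\sigma(h)\in\mathcal{I}w\mathcal{I}\}\subseteq \mathbf{H}(L)/\mathcal{I},\\
X_\mu(b)&=\{h\mathcal{K}\mid h^{-1}b\sigma(h)\in\mathcal{K}\mu(p)\mathcal{K}\}\subseteq \mathbf{H}(L)/\mathcal{K}.
\end{align*}
These are perfect schemes, and locally they are perfections of varieties \cite{Zhu}.

Assume that $b$ is basic. Then it is $\sigma$-conjugate to a representative of an element $\omega\in\widetilde W$ of length zero, and $\omega\sigma$ acts on the affine Dynkin diagram $\widetilde S$. Let $\Delta\subseteq\widetilde S$ be an $\omega\sigma$-stable subset that generates a finite group. We write $G_\Delta$ for the reductive quotient of the corresponding parahoric subgroup, with the $\FF_p$-structure given by $\omega\sigma$. Its Dynkin diagram is $\Delta$, and its Frobenius acts on $\Delta$ through $\omega\sigma$.

We need the following reduction theorem. Part (i) is the affine version, due to G\"ortz and He \cite{GH}, of a construction in \cite{DL}. Part (ii) combines a theorem of He and Nie \cite{HN} with results of He \cite[\S\S 3--4]{He}. For the mixed characteristic setting see \cite{HZZ}.

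\begin{thm}[G\"ortz--He, He--Nie, He]\label{reduction}
Let $b$ be basic and $w\in\widetilde W$.
\begin{enumerate}
\item[\textup{(i)}] Let $s\in\widetilde S$ and $w'=sw\sigma(s)$. If $\ell(w')=\ell(w)$, then $X_w(b)\cong X_{w'}(b)$. If $\ell(w')=\ell(w)-2$, then $X_w(b)$ is the disjoint union of two locally closed subschemes. Up to perfection, one is a Zariski locally trivial $\A^1$-bundle over $X_{w'}(b)$, and the other is a Zariski locally trivial $\Gm$-bundle over $X_{sw}(b)$.
\item[\textup{(ii)}] There is a sequence $w=w_0,w_1,\ldots,w_r$ with $w_{i+1}=s_iw_i\sigma(s_i)$, $s_i\in\widetilde S$, and $\ell(w_{i+1})\leq\ell(w_i)$, such that $X_{w_r}(b)$ is either empty or a disjoint union of copies of the perfection of a Deligne--Lusztig variety for one of the groups $G_\Delta$.
\end{enumerate}
\end{thm}

\begin{prop}\label{affine}
Let $b$ be basic, and assume that all the groups $G_\Delta$ are admissible. Then every component of $X_w(b)$ is inseparably rational, and every component of $X_\mu(b)$ is unirational.
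\end{prop}

\begin{proof}
Call a perfect scheme \emph{good} if it is a union of irreducible locally closed subschemes that are inseparably rational. A Zariski locally trivial $\A^1$- or $\Gm$-bundle over a good scheme is good. So is a union of good locally closed subschemes.

We prove by induction on $\ell(w)$ that $X_w(b)$ is good. Take a sequence as in Theorem \ref{reduction}(ii). If the length is constant along it, then $X_w(b)\cong X_{w_r}(b)$, which is good by Theorem \ref{main}. Otherwise let $i$ be the first index with $\ell(w_{i+1})<\ell(w_i)$. Then $X_w(b)\cong X_{w_i}(b)$ is a union of bundles over $X_{w_{i+1}}(b)$ and $X_{s_iw_i}(b)$. Both of these are good by induction.

If an irreducible locally closed subscheme contains the generic point of a component, then it is open and dense in that component. This proves the first claim.

The preimage of $X_\mu(b)$ under the surjection $\mathbf{H}(L)/\mathcal{I}\to\mathbf{H}(L)/\mathcal{K}$ is the finite union of the $X_w(b)$ with $\mathcal{I}w\mathcal{I}\subseteq\mathcal{K}\mu(p)\mathcal{K}$. So it is good. Lift the generic point of a component $\Sigma$ of $X_\mu(b)$ to this preimage. The lift lies on an irreducible inseparably rational subscheme, and that subscheme dominates $\Sigma$.
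\end{proof}

\subsection{Abelian varieties}

Let $\mathbb{D}$ be the isocrystal of a principally polarized supersingular abelian variety of dimension $g$. It is an $L$-vector space of dimension $2g$ with a $\sigma$-linear operator $\Phi$ of slope $1/2$, and with a symplectic form satisfying $\langle\Phi x,\Phi y\rangle=p\,\sigma\langle x,y\rangle$. Put $V=p\Phi^{-1}$ and $\tau=p^{-1}\Phi^2$. Let $\mathcal{J}$ be the group of automorphisms of $\mathbb{D}$ that commute with $\Phi$ and preserve the form.

Let $\MM$ be the reduced Rapoport--Zink scheme whose $k$-points are the self-dual lattices $M\subset\mathbb{D}$ stable under $\Phi$ and $V$. The group $\mathcal{J}$ acts on it. For $M\in\MM(k)$, put
$$a(M)=\dim_k M/(\Phi M+VM),\qquad \Lambda(M)=\sum_{j\geq0}\tau^jM.$$
The lattice $\Lambda=\Lambda(M)$ satisfies $\tau\Lambda=\Lambda$, and hence $V\Lambda=\Phi\Lambda$. We use the following known facts.

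\begin{enumerate}
\item[(A)] The locus $\SSS_{g,n}$ is a finite disjoint union of quotients $\Gamma\backslash\MM$, where the $\Gamma$ are discrete subgroups of $\mathcal{J}$. They are torsion-free because $n\geq3$. In particular, each component of $\SSS_{g,n}$ is the image of a component of $\MM$ \cite[Theorem 6.30]{RZ}.
\item[(B)] The perfection of $\MM$ is open and closed in $X_\mu(b)$. Here $\mathbf{H}=\mathrm{GSp}_{2g}$, the cocharacter $\mu$ is the standard minuscule one, and $b$ is the basic element with $\Phi=b\sigma$ \cite[\S 3]{Zhu}.
\item[(C)] The locus $a(M)=1$ is open and dense in $\MM$. On it, the dual lattice of $\Lambda(M)$ is $\Phi^{g-1}\Lambda(M)$. The components of this locus are exactly the nonempty sets
$$\MM_\Lambda=\{M\mid a(M)=1,\ \Lambda(M)=\Lambda\}.$$
This is the lattice form of the theory of polarized flag type quotients \cite[\S\S 1, 3, 4]{LO}; see also \cite{Viehmann}.
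\end{enumerate}

\begin{thm}\label{parity}
Let $g\geq2$, and let $n\geq3$ be prime to $p$. If $g$ is even, then every component of $\SSS_{g,n}$ is unirational. If $g$ is odd, then no component of $\SSS_{g,n}$ is unirational.
\end{thm}

\begin{proof}
We first reduce to $\MM$ and then treat the two parities. The odd case uses a computation given in Lemma \ref{fermat} in the appendix.

\emph{Reduction to $\MM$\textup{:}} By (A) and (C), a component $\Sigma$ of $\SSS_{g,n}$ is dominated by some $\MM_\Lambda$. Suppose that two points of $\MM_\Lambda$ differ by an element $\gamma\in\Gamma$. Then $\gamma\Lambda=\Lambda$. The stabilizer of $\Lambda$ in $\mathcal{J}$ is compact, and $\Gamma$ is discrete and torsion-free, so $\gamma=1$. Thus $\MM_\Lambda\to\Sigma$ is injective, and $\Sigma\approx\MM_\Lambda$ by Lemma \ref{basic}(i).

\emph{The case of even $g$\textup{:}} By (B) and Proposition \ref{affine}, it suffices to check that the groups $G_\Delta$ are admissible. The affine Dynkin diagram of $\mathrm{GSp}_{2g}$ is a chain with vertices $0,1,\ldots,g$, in which only the two end edges are double. The group is split, so $\sigma$ acts trivially on the diagram. The similitude factor of $b$ has valuation one, so $\omega$ acts by $i\mapsto g-i$.

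Let $\Delta$ be a proper subset stable under this reflection, and let $D$ be a connected component of $\Delta$. It is of type $A$ or $C$. If the reflection moves $D$, then $F_D$ is induced by its square and is trivial. If the reflection preserves $D$, then $D=\{i,i+1,\ldots,g-i\}$, and $i\geq1$ because $\Delta$ is proper. So $D$ is a diagram of type $A$ with $g-2i+1$ vertices. This number is odd, and hence $(D,F_D)$ occurs in Definition \ref{admissible}.

\emph{The case of odd $g$\textup{:}} Write $g=2m+1$. By (C), the dual of $\Lambda$ is $\Phi^{2m}\Lambda=p^m\Lambda$, so the form $(x,y)=p^m\langle x,y\rangle$ is perfect on $\Lambda$. Thus $\Lambda$ is a principally quasi-polarized superspecial Dieudonn\'e module. Such a module is an orthogonal sum of copies of the one of rank two \cite[\S 6]{LO}. Explicitly, $\Lambda$ has a basis $e_1,\Phi e_1,\ldots,e_g,\Phi e_g$ with
$$\tau e_i=e_i,\qquad (e_i,e_j)=0,\qquad (e_i,\Phi e_j)=\epsilon\,\delta_{ij}$$
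for a unit $\epsilon\in\OO$.

Let $M\in\MM_\Lambda(k)$, and let $v\in M$ generate $M/(\Phi M+VM)$. Since $\Phi M+VM\subseteq\Phi\Lambda$, the image of $M$ in $\Lambda/\Phi\Lambda$ is spanned by the class of $v$. Write this class as $\sum x_ie_i$ with $x_i\in k$. Since $\Lambda=\Lambda(M)$, the classes $\sum_i x_i^{p^{2j}}e_i$ of the vectors $\tau^jv$ span $\Lambda/\Phi\Lambda$. Hence $x_1,\ldots,x_g$ are linearly independent over $\FF_{p^2}$. For $0\leq j<m$, the self-duality of $M$ gives
$$(v,\Phi\tau^jv)=p^{m-j}\langle v,\Phi^{2j+1}v\rangle\in p\OO.$$
Modulo $p$, the left side equals $\epsilon\sum_ix_i^{1+p^{2j+1}}$. So the point $[x_1:\cdots:x_g]$ lies on the variety $\Omega$ of Lemma \ref{fermat}.

The image of $M$ in $\Lambda/\Phi\Lambda$ has constant rank one, so it defines a morphism from the perfection of $\MM_\Lambda$ to $\Omega$. Let $f$ be its composition with the map $\psi\colon\Omega\to C$ of Lemma \ref{fermat}, where $C$ is the Fermat curve of degree $p+1$.

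We claim that $f$ is not constant. Choose $\zeta\in\OO$ with $\zeta^{p+1}=1$ and $\zeta\neq1$. The linear map that sends $e_1$ to $\zeta e_1$ and $\Phi e_1$ to $\zeta^p\Phi e_1$, and fixes the other basis vectors, lies in $\mathcal{J}$. It preserves $\Lambda$, and hence also $\MM_\Lambda$. It multiplies $x_1$ by $\zeta$, and therefore changes $f(M)=[y_1:y_2:y_3]$ into $[\zeta y_1:y_2:y_3]$. All the $y_i$ are nonzero, so this is a different point. This proves the claim.

As $\MM_\Lambda$ is irreducible, $f$ embeds $k(C)$ into $k(\MM_\Lambda)^{\perf}$. The genus $p(p-1)/2$ of $C$ is positive, so $\MM_\Lambda$ is not unirational.
\end{proof}

\begin{remark}
For even $g$ the conclusion passes to the coarse moduli space without level structure, because the components of its supersingular locus are images of those of $\SSS_{g,n}$. For odd $g$ the proof needs $n\geq3$.
\end{remark}

\section{Appendix: A map to the Fermat curve}

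Let $g=2m+1$ with $m\geq1$. Let $\Omega\subset\PP^{g-1}$ be the variety of points $[x_1:\cdots:x_g]$ whose coordinates are linearly independent over $\FF_{p^2}$ and satisfy
\begin{equation}\label{hermitian}
\sum_{i=1}^g x_i^{1+p^{2j+1}}=0\qquad\text{for }0\leq j<m.
\end{equation}
Let $C\subset\PP^2$ be the curve $y_1^{p+1}+y_2^{p+1}+y_3^{p+1}=0$.

\begin{lemma}\label{fermat}
There is a morphism $\psi=[y_1:y_2:y_3]\colon\Omega\to C$ such that no $y_i$ vanishes at any point of $\Omega$, and such that
$$\psi([\zeta x_1:x_2:\cdots:x_g])=[\zeta y_1(x):y_2(x):y_3(x)]\qquad\text{whenever }\zeta^{p+1}=1.$$
\end{lemma}

\begin{proof}
For $x,y\in k^g$ put $\{x,y\}=\sum x_iy_i^p$, and write $x^{(j)}$ for the vector with coordinates $x_i^{p^{2j}}$. Let $x$ represent a point of $\Omega$, and let $0\leq r,s<m$. Then
$$\{x^{(r)},x^{(s)}\}=\sum_ix_i^{p^{2r}+p^{2s+1}}$$
is a power of $\sum_ix_i^{1+p^d}$, where $d=|2s+1-2r|$ is odd and at most $2m-1$. It vanishes by \eqref{hermitian}. Hence $\{y,y\}=0$ for every $y$ in the span of $x^{(0)},\ldots,x^{(m-1)}$.

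Choose $\theta\in\FF_{p^2}$ with $\theta^{p+1}=-1$, and consider the linear forms
$$\lambda_i(x)=x_{2i+3}-\theta x_{2i+2},\qquad 1\leq i\leq m-1.$$
Expanding along the first row, define the vector
$$y=\det\begin{pmatrix}
x^{(0)}&x^{(1)}&\cdots&x^{(m-1)}\\
\lambda_1(x^{(0)})&\lambda_1(x^{(1)})&\cdots&\lambda_1(x^{(m-1)})\\
\vdots&\vdots&&\vdots\\
\lambda_{m-1}(x^{(0)})&\lambda_{m-1}(x^{(1)})&\cdots&\lambda_{m-1}(x^{(m-1)})
\end{pmatrix}.$$
Applying $\lambda_i$ produces a determinant with two equal rows, so $\lambda_i(y)=0$. It follows that $y_{2i+2}^{p+1}+y_{2i+3}^{p+1}=0$ for $1\leq i\leq m-1$. The equation $\{y,y\}=0$ therefore reduces to
$$y_1^{p+1}+y_2^{p+1}+y_3^{p+1}=0.$$

We have $\lambda_i(x^{(j)})=\lambda_i(x)^{p^{2j}}$. So for $s=1,2,3$, the coordinate $y_s$ is the Moore determinant over $\FF_{p^2}$ of the elements $x_s,\lambda_1(x),\ldots,\lambda_{m-1}(x)$. These elements are linearly independent over $\FF_{p^2}$, and so $y_s\neq0$. The three determinants are homogeneous polynomials in $x$ of the same degree, so they define a morphism $\Omega\to C$. Finally, $y_1$ is $\FF_{p^2}$-linear in $x_1$, while $y_2$ and $y_3$ do not involve $x_1$.
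\end{proof}

\end{document}
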